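\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title{Chern Residues and Action Quantization\\ across Thin Singular Loci}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the topological action of a gauge field is quantized on $X\setminus\Sigma$, where $X$ is a closed manifold of dimension $n\ge4$ and $\Sigma$ is any closed set missed, in local charts, by almost every $2$-plane. This includes every closed set of zero $(n-2)$-dimensional Hausdorff measure. The curvature is assumed to lie in $L^{n/2}$, and the Hermitian part of a $gl(N,\mathbb C)$ connection in $L^n$. No field equation or matching condition is imposed. The bundle extends over $\Sigma$, its Chern forms represent integral classes, and in four dimensions the \emph{residues} about $\Sigma$ are integers. In four dimensions the Hausdorff measure condition and the curvature exponent are both sharp.

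The proof rests on a smoothing of connections which bounds the new curvature \emph{pointwise} by averages of the old. It also gives Coulomb gauges, in every dimension $n\ge4$, for all $L^2$ potentials whose curvature has small Morrey norm.
\end{abstract}

\section{Introduction}

A smooth connection with curvature $K$ over a closed oriented $4$-manifold $X$ has a \emph{quantized} topological action:
\begin{equation}
\int c_2(K)\equiv\frac1{8\pi^2}\int\big(\Tr K\wedge K-\Tr K\wedge\Tr K\big)\in\mathbb Z. \label{action}
\end{equation}
If the bundle is given only outside a singular locus $\Sigma$, this integral need not be an integer \cite{fhp}. We ask which loci leave (\ref{action}) intact.

Cohen \cite{cohen} considers $gl(2,\mathbb C)$ spin bundles over $\mathbb S^1\times\mathbb S^3$ with the world tubes of particles removed. His residue theorem concerns periods of products of \emph{pure gauge} potentials $\ell^{-1}d\ell$ over cycles in the regular region. From it he argues that the action is quantized when the fields in each singular domain match the vacuum outside. We take the Chern form (\ref{action}) as the precise version of that action. We allow arbitrary curvature of finite action, and drop the matching condition.

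Uhlenbeck \cite{u85} proved (\ref{action}) for unitary connections with $L^2$ curvature and \emph{point} singularities. Along a smooth \emph{surface}, Sibner and Sibner \cite{ss} identified the obstruction to extension as a limit holonomy; see also \cite{km,shev}. For loci with no smooth structure, Tao and Tian \cite{tt} constructed Coulomb gauges for small stationary Yang--Mills fields across closed sets of finite Hausdorff measure $\mathcal H^{n-4}$. The largest general closed sets treated so far, to our knowledge, are those of finite $\mathcal H^{n-3}$ measure in the gauge construction of Smith and Uhlenbeck \cite[Appendix C]{su}, used recently in \cite{chen}.

A second line of work treats rough potentials. Meyer and Rivi\`ere \cite{mr} assume that the connection can be approximated by smooth ones with small curvature. Petrache and Rivi\`ere \cite{pr}, and Caniato and Rivi\`ere \cite{cr}, obtain Coulomb gauges in dimension five, assuming that four-dimensional slices already have local Sobolev gauges. In dimension four the existence of such gauges is part of their definition of a weak connection.

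We gain a full dimension in the size of the locus, and need no approximation or slicing hypothesis. For unitary connections in four dimensions, our main result (Theorem 3) gives
\[
\mathcal H^2(\Sigma)=0,\quad\int_{X\setminus\Sigma}|K|^2<\infty
\quad\Longrightarrow\quad\int_{X\setminus\Sigma}c_2(K)\in\mathbb Z .
\]
A sphere of arbitrarily small area, by contrast, allows every real value. The theorem also covers purely unrectifiable loci of finite $\mathcal H^{n-2}$ measure, complex connections, and all Chern classes in all dimensions $n\ge4$. There are four stages in the proof:
\begin{enumerate}
\item On each ball, find a frame whose potential is bounded in $L^1$ by the curvature.
\item Replace the transition functions between these frames by constant matrices, and build from them a \emph{smooth} bundle which covers $\Sigma$.
\item Put the smooth bundles in Coulomb gauge, and let the radius of the balls tend to zero.
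\item Glue the limiting frames, and compute the Chern forms.
\end{enumerate}

\section{Weak Connections and Thin Singular Loci}

Throughout, $n\ge4$ and $E$ is a smooth Hermitian bundle of rank $N$. Matrices carry the operator norm, and $B_\rho=B(0,\rho)\subset\mathbb R^n$. In Sections 2--5 the constants $C$ depend only on $n$, $N$ and the structure group.

A \emph{weak connection} is $\nabla=\nabla_0+b$, where $\nabla_0$ is smooth and unitary and $b\in L^2_{loc}$ is a skew-Hermitian $1$ form. We require its distributional curvature
\[
F=F_0+d_{\nabla_0}b+b\wedge b
\]
to lie in $L^1_{loc}$. A \emph{frame} is a $W^{1,1}_{loc}$ section $e$ of $\operatorname{Hom}(\mathbb C^N,E)$ which is unitary almost everywhere. Its \emph{potential} is $a=e^*\nabla e$. If $e\in W^{1,2}_{loc}$, the product rule for bounded Sobolev functions gives
\begin{equation}
da+a\wedge a=e^*Fe. \label{cov}
\end{equation}
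The same holds for non-unitary connections with $L^2_{loc}$ coefficients and $L^1_{loc}$ curvature.

Let $\Sigma$ be relatively closed in an open set $O\subset\mathbb R^n$. A linear $2$-plane $P$ is \emph{good} if the orthogonal projection of $\Sigma$ to $P^\perp$ has measure zero. We call $\Sigma$ \emph{thin} if almost every $P$ is good, that is, if almost every affine $2$-plane misses $\Sigma$. This property is invariant under affine maps, and implies that $\Sigma$ has volume zero. A closed subset of a manifold is thin if it is thin in some chart about each of its points.

Closed sets with $\mathcal H^{n-2}(\Sigma)=0$ are thin. So are closed purely $(n-2)$-unrectifiable sets of finite $\mathcal H^{n-2}$ measure, by the Besicovitch--Federer projection theorem \cite[Ch.~18]{mat}.

\begin{description}
\item[Lemma 1:] Let $\Sigma\subset O$ be thin. Let $u$ be a function or a $1$ form, with $du=v$ in distributions on $O\setminus\Sigma$. If $u,v\in L^1_{loc}(O)$, then $du=v$ on $O$.

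\item[Proof:] Fix $\varphi\in C_c^\infty(O)$ and a good plane $P$, and let $\pi$ be the projection to $P^\perp$. The set $\pi(\Sigma\cap\operatorname{supp}\varphi)$ is compact and null. Choose smooth functions $0\le\chi_k\le1$ on $P^\perp$ which vanish near it and tend to $1$ off it. For $\xi,\eta\in P$, test the identity
\[
\partial_\xi u=v(\xi),\qquad\text{or}\qquad\partial_\xi u(\eta)-\partial_\eta u(\xi)=v(\xi,\eta),
\]
against $\varphi\cdot(\chi_k\circ\pi)$. No derivative falls on $\chi_k\circ\pi$, so dominated convergence gives the identity against $\varphi$. Good planes are dense, and the claim follows. $\blacksquare$
\end{description}

For functions, the same proof works for any relatively closed set which is missed by almost every \emph{line}.

\section{Vector Potentials from Radial Transport}

Averaging over the origin of a radial gauge, so as to avoid a singular set, is a device of Tao and Tian \cite{tt}. We need only an $L^1$ estimate from it. Thinness is what makes the radial frame a Sobolev frame across the \emph{shadow} of $\Sigma$.

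\begin{description}
\item[Lemma 2:] Let $B$ be a ball of radius $\rho$, let $\Sigma\subset B$ be thin, and let $\nabla$ be a weak connection on $E\to B\setminus\Sigma$ with $|F|\in L^1(B)$. There is a frame $e$ on $B\setminus\Sigma$ with
\begin{equation}
\int_B|\nabla e|\le C\rho\int_B|F|. \label{rad}
\end{equation}

\item[Proof:] We first choose smooth unitary connections $\nabla_j=\nabla_0+b_j$ on $B\setminus\Sigma$ with
\begin{equation}
\|b_j-b\|_{L^2(B)}+\|F_j-F\|_{L^1(B)}\le2^{-j}. \label{ms}
\end{equation}
To do so, take a locally finite partition of unity $\{\chi_k\}$ on $B\setminus\Sigma$, with compact supports in trivializing charts. Each $\chi_kb$ is in $L^2$, and its exterior derivative is in $L^1$. Mollify it, keeping the supports locally finite, and call the error $\gamma_k$. The norms $\|\gamma_k\|_2$, $\|d_{\nabla_0}\gamma_k\|_1$ and $\|\,|b||\gamma_k|\,\|_1$ can be made as small as we please for each $k$. With $\gamma=\sum\gamma_k$, the curvature changes by $d_{\nabla_0}\gamma+b\wedge\gamma+\gamma\wedge b+\gamma\wedge\gamma$. This gives (\ref{ms}).

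For $p\in B\setminus\Sigma$, the shadow
\[
S_p=\{x\in B:[p,x]\cap\Sigma\ne\emptyset\}
\]
is relatively closed. If a line $x+\mathbb R\xi$ meets $S_p$, then the plane $p+\operatorname{span}(x-p,\xi)$ meets $\Sigma$. This happens only for a null set of triples $(p,x,\xi)$. By Fubini's theorem, for almost every $p$, almost every line misses $S_p$.

For $f\ge0$ put
\[
R_pf(x)=|x-p|\int_0^1f(p+t(x-p))\,dt .
\]
Changing variables in $x$ when $t\ge\frac12$, and in $p$ when $t\le\frac12$, we find
\[
\int_B\int_BR_pf(x)\,dx\,dp\le2^{n+1}\rho\,|B|\int_Bf .
\]
We may therefore fix $p\in B\setminus\Sigma$ so that almost every line misses $S_p$, and
\begin{equation}
\int_BR_p|F|\le C\rho\int_B|F|,\qquad\sum_j\int_BR_p|F_j-F|<\infty. \label{goodp}
\end{equation}

Transport a unitary basis of $E_p$ along rays with $\nabla_j$. This gives a smooth frame $e_j$ on the star-shaped open set $B\setminus S_p$. Its potential at $x$ is $\int_0^1t\,\iota_{x-p}F_j(p+t(x-p))\,dt$, with $F_j$ written in that frame. Hence
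\begin{equation}
|\nabla_je_j|\le CR_p|F|+CR_p|F_j-F|. \label{dom}
\end{equation}
By the remark after Lemma 1, $e_j\in W^{1,1}_{loc}(B\setminus\Sigma)$.

The last term of (\ref{dom}) tends to zero in $L^1$. So in smooth local trivializations the $de_j$ are bounded in $L^1$ and uniformly integrable. By the Rellich and Dunford--Pettis theorems, a subsequence converges almost everywhere, and weakly in $W^{1,1}_{loc}$, to a frame $e$. It satisfies $|\nabla e|\le CR_p|F|$, and (\ref{goodp}) gives (\ref{rad}). $\blacksquare$
\end{description}

\section{Smooth Bundles from Approximate Cocycles}

Mollifying a potential does not control its curvature, because of the term $b\wedge b$. We instead pass through a finite set of constant matrices, a lattice gauge field of mesh $r$. The reconstruction of a bundle from such data is familiar from lattice gauge theory \cite{lus} and from almost flat bundles \cite{cgm}, where the projection used below is standard. What we add is the pointwise bound (\ref{point}) and the comparison (\ref{comp}) with the singular connection.

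\begin{description}
\item[Theorem 1:] There is $\delta_0=\delta_0(n,N)>0$ with the following property. Let $\Sigma\subset B_2$ be thin, and let $\nabla$ be a weak connection on $E\to B_2\setminus\Sigma$ with $|F|\in L^1(B_2)$. For $0<r<\frac15$, let $f_r(x)$ be the mean of $|F|$ over $B(x,5r)$. Suppose that $r^2f_r\le\delta_0$ on $\bar B_1$.

Then there are a finite-dimensional Hermitian space $H$, a smooth field $\Pi$ of rank-$N$ orthogonal projections of $H$ over \emph{all} of $\bar B_1$, and a $W^{1,1}_{loc}$ isometric embedding $J:E\to H$ over $B_1\setminus\Sigma$, as follows. The connection $\Pi d$ on $\operatorname{Im}\Pi$ has curvature
\begin{equation}
|F_\Pi|\le Cf_r. \label{point}
\end{equation}
For every $W^{1,2}$ frame $w$ of $\operatorname{Im}\Pi$, with potential $a=w^*dw$, the map $s=J^*w$ satisfies $|s|\le1$ and
\begin{equation}
\int_{B_1}\Big(|\nabla s-sa|+\frac1r|s^*s-1|\Big)\le Cr\int_{B_2}|F|. \label{comp}
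\end{equation}

\item[Proof:] Let $\{x_i\}$ be a maximal $r/2$-separated subset of $\bar B_1$. Choose smooth real functions $\psi_i$ on $\bar B_1$, supported in $B(x_i,r)$, with
\[
\sum\psi_i^2=1,\qquad|d\psi_i|\le C/r .
\]
The balls $O_i=B(x_i,3r)$ have bounded overlap. Let $e_i$ be a frame on $O_i\setminus\Sigma$ given by Lemma 2.

\emph{The constant matrices.} Suppose $|x_i-x_j|<4r$. Then $O_i\cap O_j$ is convex, has diameter at most $6r$, and contains a ball of radius $r$. The unitary matrix $g_{ij}=e_i^*e_j$ satisfies $|dg_{ij}|\le|\nabla e_i|+|\nabla e_j|$ off $\Sigma$. By Lemma 1 it belongs to $W^{1,1}(O_i\cap O_j)$.

Let $U_{ij}$ be a unitary matrix nearest to its mean $\bar g_{ij}$, chosen so that $U_{ji}=U_{ij}^*$ and $U_{ii}=1$. Then $|g_{ij}-U_{ij}|\le2|g_{ij}-\bar g_{ij}|$. Poincar\'e's inequality and (\ref{rad}) give
\[
\int_{O_i\cap O_j}|g_{ij}-U_{ij}|\le Cr^2\int_{O_i\cup O_j}|F| .
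\]
For all other pairs $\psi_i\psi_j=0$, and we set $U_{ij}=0$.

Fix $x\in\bar B_1$, and write $\delta=r^2f_r(x)$ and $I=\{i:|x_i-x|<2r\}$. The set $I$ has at most $C$ elements, and $\psi_i$ vanishes on $B(x,r)$ for $i\notin I$. For $i\in I$ we have $B(x,r)\subset O_i\subset B(x,5r)$. Therefore
\begin{equation}
\int_{B(x,r)}|g_{ij}-U_{ij}|\le C\delta r^n\qquad(i,j\in I). \label{mean}
\end{equation}
Averaging the identity $g_{ik}g_{kj}=g_{ij}$ over $B(x,r)$, we obtain
\begin{equation}
|U_{ik}U_{kj}-U_{ij}|\le C\delta\qquad(i,j,k\in I). \label{cocycle}
\end{equation}

\emph{The smooth bundle.} On $H=\bigoplus_i\mathbb C^N$ consider the smooth Hermitian block matrix
\[
Q=(\psi_i\psi_jU_{ij}).
\]
Fix $k\in I$. On $B(x,r)\cap\bar B_1$, the column $z=(\psi_iU_{ik})_i$ satisfies
\[
z^*z=1,\qquad z^*dz=\sum\psi_i\,d\psi_i=0 .
\]
Thus $\Pi'=zz^*$ is a rank-$N$ projection, and $z$ is a parallel frame of its image. The curvature $\Pi'\,d\Pi'\wedge d\Pi'\,\Pi'$ therefore \emph{vanishes}. The blocks of $\Pi'$ are $\psi_i\psi_jU_{ik}U_{kj}$, so (\ref{cocycle}) gives
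\begin{equation}
|Q-\Pi'|+r|dQ-d\Pi'|\le C\delta,\qquad r|d\Pi'|\le C. \label{Q}
\end{equation}
Only the blocks indexed by $I$ are nonzero here, so the constants do not depend on $\dim H$.

If $\delta_0$ is small, the spectrum of $Q$ lies within $\frac14$ of $\{0,1\}$, with exactly $N$ eigenvalues near $1$. Define
\[
\Pi=\frac1{2\pi i}\oint_{|\zeta-1|=1/2}(\zeta-Q)^{-1}d\zeta .
\]
This is smooth on $\bar B_1$, and does not depend on $x$ or $k$. The same formula applied to $\Pi'$ returns $\Pi'$. The resolvent identity and (\ref{Q}) now give
\begin{equation}
|\Pi-\Pi'|+r|d\Pi-d\Pi'|\le C\delta\quad\text{on }B(x,r)\cap\bar B_1. \label{Pi}
\end{equation}
So $F_\Pi=\Pi\,d\Pi\wedge d\Pi\,\Pi$ differs from the vanishing curvature of $\Pi'$ by at most $C\delta/r^2$. Evaluating at $x$ proves (\ref{point}).

\emph{The comparison.} Put $Jv=(\psi_ie_i^*v)_i$. Then $J^*J=1$ and $JJ^*=(\psi_i\psi_jg_{ij})$. Apply (\ref{mean}), (\ref{Q}) and (\ref{Pi}) at each $x=x_i$, and sum:
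\begin{equation}
\int_{B_1}|JJ^*-\Pi|\le Cr^2\int_{B_2}|F|. \label{JJ}
\end{equation}
Since $s^*s-1=w^*(JJ^*-\Pi)w$, this bounds the second term of (\ref{comp}).

For the first term write $\nabla J^*=T_1+T_2$, with the rows $T_1=(\psi_i\nabla e_i)_i$ and $T_2=(d\psi_i\,e_i)_i$. From $w=\Pi w$ we have $dw=wa+(1-\Pi)d\Pi\,w$, and so
\[
\nabla s-sa=T_1w+T_2w+J^*(1-\Pi)d\Pi\,w .
\]
Now $T_2J=\sum\psi_id\psi_i=0$ and $J^*JJ^*=J^*$. Hence
\[
T_2w=T_2(\Pi-JJ^*)w,\qquad J^*(1-\Pi)=J^*(JJ^*-\Pi).
\]
It follows that
\[
|\nabla s-sa|\le C\sum_i|\psi_i||\nabla e_i|+\frac Cr|JJ^*-\Pi| .
\]
Estimates (\ref{rad}) and (\ref{JJ}) complete the proof. $\blacksquare$
\end{description}

\section{Coulomb Frames across the Singular Loci}

Extend functions by zero outside their domains, and define the \emph{Morrey norms}
\[
\|u\|_{M^q}=\sup_{x,\rho}\Big(\rho^{4-n}\int_{B(x,\rho)}|u|^q\Big)^{1/q},\qquad q=2,4 .
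\]
We measure curvatures in a space $Y$ and potentials in a space $Z$, in either of two cases.
\begin{description}
\item[Lebesgue Case:] $(Y,Z)=(L^{n/2},L^n)$, with a smooth metric sufficiently $C^1$-close to the Euclidean one.
\item[Morrey Case:] $(Y,Z)=(M^2,M^4)$, with the Euclidean metric.
\end{description}

We use two known results. The first is the Coulomb gauge theorem for \emph{smooth} connections. There is $\varepsilon_0>0$ such that a smooth unitary connection over $\bar B_1$ with $\|F\|_Y\le\varepsilon_0$ has a $W^{1,2}$ frame whose potential satisfies
\begin{equation}
\int_{B_1}\langle a,d\varphi\rangle=0\ \text{ for all }\varphi\in W^{1,2}(B_1),\qquad
\|a\|_Z+\|\partial a\|_Y\le C\|F\|_Y. \label{coul}
\end{equation}
Here $\partial a$ denotes all first derivatives. The Lebesgue case, in which the frame is continuous, is Uhlenbeck's theorem \cite{u82}, \cite[Ch.~6]{weh}. The Morrey case is due to Meyer and Rivi\`ere \cite{mr} and to Tao and Tian \cite{tt}. (The latter use a cube, which would serve equally well here.)

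The second is the inequality
\begin{equation}
\|\,|a|\varphi\,\|_{L^2(B)}\le C\|a\|_{Z(B)}\|d\varphi\|_{L^2(B)}, \label{fp}
\end{equation}
valid on any ball $B$ for $\varphi\in W^{1,2}(B)$ with zero trace or zero mean. For $Z=L^n$ it follows from the H\"older and Sobolev inequalities. For $Z=M^4$ it is the Fefferman--Phong inequality \cite{fef}. The zero-mean version follows by extension and Poincar\'e's inequality.

\begin{description}
\item[Theorem 2:] In either case there is $\varepsilon>0$ with the following property. Let $\Sigma\subset B_2$ be thin, and let $\nabla$ be a weak connection on $E\to B_2\setminus\Sigma$ with $\|F\|_{Y(B_2)}\le\varepsilon$. Then $E$ has a frame $e\in W^{1,2}_{loc}(B_1\setminus\Sigma)$ whose potential $a$ belongs to $W^{1,2}$ of the \emph{whole} ball $B_1$, and satisfies (\ref{coul}) with $\|F\|_{Y(B_2)}$ on the right.

If $\nabla$ comes from a principal bundle with compact group $G\subset U(N)$, then $e$ may be taken to be a $G$-frame, with $\varepsilon$ depending on $G$.

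\item[Proof:] H\"older's inequality gives $r^2f_r\le C\varepsilon$, so Theorem 1 applies for every $r<\frac15$. The function $f_r$ is an average of translates of $|F|$. By Minkowski's inequality and (\ref{point}),
\[
\|F_\Pi\|_{Y(B_1)}\le C\|F\|_{Y(B_2)}\le\varepsilon_0 .
\]
Thus $\operatorname{Im}\Pi$ has a frame $w_r$ whose potential $a_r$ satisfies (\ref{coul}) uniformly in $r$. Along a sequence $r\to0$, the $a_r$ converge weakly in $W^{1,2}(B_1)$, and strongly in $L^2$, to a form $a$. By lower semicontinuity of the norms, $a$ satisfies (\ref{coul}).

Let $s_r$ be the corresponding maps of Theorem 1. In a smooth local trivialization off $\Sigma$, where $\nabla=d+A$, estimate (\ref{comp}) gives
\[
ds_r=s_ra_r-As_r+o(1),\qquad s_r^*s_r=1+o(1)\qquad\text{in }L^1 .
\]
As $|s_r|\le1$, the $s_r$ are bounded in $W^{1,1}_{loc}(B_1\setminus\Sigma)$. A subsequence converges almost everywhere to a unitary $e$ with $\nabla e=ea$. This identity shows that $e\in W^{1,2}_{loc}$, and proves the first assertion.

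For the second, choose an orthogonal representation $\lambda$ of $U(N)$ and a vector $v$ whose stabilizer is exactly $G$. These exist by the Mostow--Palais theorem \cite[Ch.~0]{bre}. The function $\sigma=\lambda(e^{-1})v$, computed in any local $G$-trivialization, is well defined and bounded. It satisfies $d\sigma=-\lambda_*(a)\sigma$ off $\Sigma$, and hence on $B_1$ by Lemma 1. Let $\bar\sigma$ be its mean. The first part of (\ref{coul}), followed by (\ref{fp}), gives
\[
\int_{B_1}|d\sigma|^2=-\int_{B_1}\langle\lambda_*(a)(\sigma-\bar\sigma),d\sigma\rangle\le C\varepsilon\int_{B_1}|d\sigma|^2 .
\]
For small $\varepsilon$, $\sigma$ is therefore a constant $\lambda(u)v$, with $u\in U(N)$. Then $eu$ is the required $G$-frame. $\blacksquare$
\end{description}

Theorem 2 has content even when $\Sigma$ is empty. For $n=4$ it shows that \emph{every} skew-Hermitian $A\in L^2$ with $dA+A\wedge A\in L^2$ is locally equivalent, by a $W^{1,2}$ gauge transformation, to a $W^{1,2}$ potential. This is the condition imposed by definition in \cite{pr}.

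\section{Chern Classes and Quantization of Action}

A $gl(N,\mathbb C)$ connection on a Hermitian bundle splits uniquely as $D=\nabla+\Phi$, with $\nabla$ unitary and $\Phi$ a Hermitian $1$ form. For $N=2$ these correspond to the electroweak and gravitational potentials of \cite{cohen}. The curvature of $D$ splits into skew-Hermitian and Hermitian parts as
\begin{equation}
K=(F+\Phi\wedge\Phi)+d_\nabla\Phi. \label{split}
\end{equation}
Its Chern forms are defined by $\det(1+\frac i{2\pi}K)=\sum c_k(K)$. We can now prove the main result.

\begin{description}
\item[Theorem 3:] Let $X$ be a closed Riemannian manifold of dimension $n\ge4$, and let $\Sigma\subset X$ be thin. Let $D=\nabla+\Phi$ be a connection with $L^2_{loc}$ coefficients on a Hermitian bundle $E\to X\setminus\Sigma$. Suppose that its distributional curvature $K$ on $X\setminus\Sigma$ is a function, and that
\begin{equation}
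\int_{X\setminus\Sigma}\big(|K|^{n/2}+|\Phi|^n\big)<\infty. \label{finite}
\end{equation}
\begin{enumerate}
\item[(a)] There are a smooth Hermitian bundle $\bar E\to X$ and a unitary $W^{1,2}_{loc}$ isomorphism $E\cong\bar E|_{X\setminus\Sigma}$ which carries $\nabla$ to a $W^{1,n/2}$ connection over all of $X$. The isomorphism is continuous if $\nabla$ is smooth.
\item[(b)] Every product $c_{k_1}(K)\wedge\dots\wedge c_{k_m}(K)$ of degree at most $n$ is integrable, is closed as a current on $X$, and represents $c_{k_1}(\bar E)\cdots c_{k_m}(\bar E)$. If its degree is $n$ and $X$ is oriented, its integral over $X\setminus\Sigma$ is an \emph{integer}.
\end{enumerate}

\item[Proof:] By (\ref{split}), $F\in L^{n/2}$. About any point take a chart in which $\Sigma$ is thin. After a linear change and a dilation, the rescaled metric on $B_2$ is nearly Euclidean and $\|F\|_{L^{n/2}(B_2)}\le\varepsilon$. Theorem 2 thus provides a finite cover $\{V_\alpha\}$ of $X$, and frames $e_\alpha$ on $V_\alpha\setminus\Sigma$, whose potentials satisfy
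\[
a_\alpha\in W^{1,n/2}(V_\alpha)\subset L^n(V_\alpha),\qquad d^*a_\alpha=0
\]
for the metric of $X$. The transition function $h=h_{\alpha\beta}=e_\alpha^*e_\beta$ obeys
\begin{equation}
dh=ha_\beta-a_\alpha h \label{trans}
\end{equation}
off $\Sigma$. By Lemma 1 this holds on all of $V_\alpha\cap V_\beta$. Hence $h\in W^{1,n}\cap W^{2,n/2}$.

\emph{Continuity.} Transitions between Coulomb frames are known to be continuous (see \cite{sil} and its references); we give the short argument. Taking the divergence of (\ref{trans}) yields
\[
|\Delta h|\le C(|a_\alpha|+|a_\beta|)|dh| .
\]
On a small ball $B(x,\rho)$, let $h_0$ be harmonic with the boundary values of $h$. Let $\eta$ be the $L^n$ norm of $|a_\alpha|+|a_\beta|$ on this ball. Testing with $h-h_0$ and using (\ref{fp}) gives $\|d(h-h_0)\|_2\le C\eta\|dh\|_2$. With the interior estimate for $h_0$, we obtain
\[
\|dh\|_{L^2(B(x,\theta\rho))}\le C(\theta^{n/2}+\eta)\|dh\|_{L^2(B(x,\rho))},\qquad0<\theta<\tfrac12 .
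\]
Choose first $\theta$, and then a bound on $\rho$, so that the factor is at most $\theta^{(n-1)/2}$. Iteration gives $\int_{B(x,\rho)}|dh|^2=O(\rho^{n-1})$, locally uniformly in $x$. By Morrey's growth theorem $h$ is H\"older continuous.

If $\nabla$ is smooth, Uhlenbeck's theorem gives a continuous Coulomb frame near each point off $\Sigma$. The same argument applies to its transition to $e_\alpha$. So in that case $e_\alpha$ is continuous off $\Sigma$.

\emph{The bundle.} Take smooth $\psi_\alpha$, supported in $V_\alpha$, with $\sum\psi_\alpha^2=1$. Put $J=(\psi_\alpha e_\alpha^*)_\alpha$. Then $\Pi=JJ^*=(\psi_\alpha\psi_\beta h_{\alpha\beta})$ is a rank-$N$ projection of class $C^0\cap W^{2,n/2}$ on all of $X$. This class is closed under products and smooth compositions. Choose a smooth orthogonal projection $\Pi_0$ with $|\Pi-\Pi_0|<\frac12$, and let $\bar E=\operatorname{Im}\Pi_0$. The matrix
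\[
T=\Pi_0\Pi\,(\Pi\Pi_0\Pi+1-\Pi)^{-1/2}
\]
maps $\operatorname{Im}\Pi$ unitarily onto $\bar E$. Our isomorphism is $TJ$. It carries $e_\alpha$ to $T(\psi_\beta h_{\beta\alpha})_\beta$, a $C^0\cap W^{2,n/2}$ frame of $\bar E$ on all of $V_\alpha$. In this frame the connection has potential $a_\alpha$. It is therefore $\nabla_0+b$, with $\nabla_0$ smooth and $b\in W^{1,n/2}(X)$. This proves (a).

\emph{The Chern forms.} On $\bar E$ we have $D=\nabla_0+\omega$, where $\omega=b+\Phi\in L^n$. By (\ref{cov}),
\[
d_{\nabla_0}\omega=K-F_0-\omega\wedge\omega\in L^{n/2}
\]
off $\Sigma$, and by Lemma 1 this holds on $X$. A partition of unity and mollification give smooth $\omega_j\to\omega$ in $L^n$, with $d_{\nabla_0}\omega_j\to d_{\nabla_0}\omega$ in $L^{n/2}$. The curvatures $K_j$ of $\nabla_0+\omega_j$ then tend to $K$ in $L^{n/2}$.

A product of Chern forms of degree at most $n$ is a polynomial of degree at most $n/2$ in the curvature. The products formed from $K_j$ therefore converge in $L^1$ to that formed from $K$. Each of them is closed and represents the stated class of $\bar E$, and both properties pass to the limit. $\blacksquare$
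\end{description}

\section{Residues and Fluxes about the Singular Loci}

We return to four dimensions. For a matrix-valued $1$ form $\Omega$, the Chern--Simons form
\[
cs(\Omega)=\frac1{8\pi^2}\Big[\Tr\big(\Omega\wedge d\Omega+\tfrac23\Omega\wedge\Omega\wedge\Omega\big)-\Tr\Omega\wedge d\Tr\Omega\Big]
\]
is a primitive of the second Chern form of $d+\Omega$. It measures from the boundary the contribution of the singularities inside a domain.

\begin{description}
\item[Corollary 1:] Let $W$ be a compact oriented $4$-manifold with boundary, and let $\Sigma$ be a compact thin set in its interior. Let $D$ be a smooth connection on $E\to W\setminus\Sigma$ with $K\in L^2$ and $\Phi\in L^4$. Let $\Omega$ be its potential in any smooth trivialization $\ell$ of $E$ along $\partial W$, not necessarily unitary. Then the \emph{residue}
\begin{equation}
\int_{W\setminus\Sigma}c_2(K)-\int_{\partial W}cs(\Omega) \label{res}
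\end{equation}
is an integer.

\item[Proof:] Form the double $X=W\cup W'$. Extend $\ell$ to a collar, and use it to continue $E$ as a trivial bundle over $W'$. Extend the potential and the Hermitian metric smoothly over $W'$. By Stokes' theorem, $W'$ contributes $-\int_{\partial W}cs(\Omega)$ to the integral of $c_2$. So (\ref{res}) is the integer given by Theorem 3. $\blacksquare$
\end{description}

For the trivial connection, $\Omega=\ell^{-1}d\ell$ and (\ref{res}) reduces to the winding number $\frac1{24\pi^2}\int_{\partial W}\Tr(\ell^{-1}d\ell)^3$. This is the standard form of the $3$-cycle residue in \cite{cohen}.

\begin{description}
\item[Corollary 2:] Suppose $D$ is smooth in Theorem 3. The flux $\frac i{2\pi}\int_S\Tr K$ through a closed oriented surface $S\subset X\setminus\Sigma$ is the integer $c_1(\bar E)[S]$. It depends only on the homology class of $S$ in $X$.

\item[Proof:] By (a), $E|_S$ and $\bar E|_S$ are continuously isomorphic. $\blacksquare$
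\end{description}

Since $H_2(\mathbb S^1\times\mathbb S^3)=0$, a thin locus in compactified Minkowski space can be surrounded by nonzero first Chern flux only if (\ref{finite}) fails.

\section{The Codimension-Two Threshold}

Two examples, both of known type \cite{fhp,km}, show that Theorem 3 is sharp on every closed oriented $4$-manifold $X$. Both use $SU(2)$ connections on $X\times\mathbb C^2$.

\emph{Loci of positive area.} Let $\Sigma$ be a small round $2$-sphere in a chart, with tubular neighborhood $\mathbb S^2\times\mathbb D^2$. Over $\mathbb S^2$ split $\mathbb C^2=L\oplus L^{-1}$, with $\deg L=1$, and let $\tau=\operatorname{diag}(i,-i)$. Choose a smooth connection $\nabla_0$ on $X$ which, on the tube, is pulled back from a diagonal connection on $\mathbb S^2$. There $F_0=\kappa\tau$, with $\int_{\mathbb S^2}\kappa=\pm2\pi$.

Let $\vartheta$ be the angle in $\mathbb D^2$. Let $\chi$ be a compactly supported radial function on $\mathbb D^2$, equal to $1$ near the center. Then $\nabla_t=\nabla_0+t\chi\,d\vartheta\,\tau$ is smooth off $\Sigma$, and on the tube it has the \emph{bounded} curvature $F_t=(\kappa+t\,d\chi\wedge d\vartheta)\tau$. As $\int_Xc_2(F_0)=0$,
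\[
\int_{X\setminus\Sigma}c_2(F_t)=-\frac{4t}{8\pi^2}\int\kappa\wedge d\chi\wedge d\vartheta=\pm2t .
\]
So $\mathcal H^2(\Sigma)=0$ cannot be replaced by any positive bound on the area.

\emph{Smaller exponents.} In a chart let $g(x)=x/|x|\in\mathbb S^3=SU(2)$. Put $A=t\chi(|x|)g^{-1}dg$, with $\chi$ a cutoff equal to $1$ near $0$. Then $|F|=O(|x|^{-2})$, so $F\in L^q$ for all $q<2$. The form $c_2(F)$ vanishes near $0$, where $A$ is pulled back from $\mathbb S^3$. By Stokes' theorem its integral is $\pm(3t^2-2t^3)$. So the exponent $2$ cannot be lowered, even when $\Sigma$ is a point.

At the threshold we can still say exactly which connections extend. A compact set has \emph{zero capacity} if there are smooth $0\le\chi_k\le1$, vanishing near it, with $\chi_k\to1$ almost everywhere and $\|d\chi_k\|_2\to0$. Every compact set of finite $\mathcal H^{n-2}$ measure has this property \cite[\S4.7]{eg}. For such sets, which need have no normal circles, the following criterion takes the place of the holonomy condition of \cite{ss}.

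\begin{description}
\item[Corollary 3:] Let $X$ be a closed manifold of dimension $n\ge4$, and let $\Sigma\subset X$ be closed with zero capacity. Let $\nabla$ be a weak connection on $E\to X\setminus\Sigma$ with $F\in L^{n/2}$. Conclusion (a) of Theorem 3 holds \emph{if and only if} each point of $\Sigma$ has a neighborhood $O$, and a frame on $O\setminus\Sigma$, whose potential lies in $L^2(O)$. In that case (b) holds for $K=F$.

\item[Proof:] For necessity, use a smooth local frame of $\bar E$. Conversely, let $e$ be such a frame, with potential $A$. Test the identity $dA+A\wedge A=e^*Fe$ against $\chi_k\varphi$, where $\varphi$ is a test form on $O$. The term containing $d\chi_k$ is $O(\|A\|_2\|d\chi_k\|_2)$, which tends to zero. So $d+A$ is a weak connection on all of $O$, with curvature in $L^{n/2}$.

Theorem 2, with empty singular set, now supplies Coulomb frames about every point of $X$. The same cutoffs extend (\ref{trans}) across $\Sigma$, and the proof of (a) proceeds as before. Part (b) follows by approximating $b$ in $W^{1,n/2}(X)$. $\blacksquare$
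\end{description}

\section{Conclusions and Open Questions}

For unitary connections in four dimensions, finite action alone forces the topological action and the residues to be integers across every thin locus. For $gl(N,\mathbb C)$ connections it suffices to add $\Phi\in L^4$. In terms of Hausdorff measure, codimension two is the exact threshold. The Appendix shows that thin loci are also removable for the Yang--Mills equation, under the hypothesis of Theorem 2.

Our results concern Chern numbers, residues and first Chern fluxes. They do not establish the physical identifications in \cite{cohen}, its quantization of \emph{electric} flux, or its value for the fine structure constant.

Thinness is sufficient for every finite-action connection to extend, and we do not claim that it is necessary. Is there a geometric description of all closed sets with this property? And how far can the condition on $\Phi$ be relaxed?

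\section{Appendix}

A weak connection with $F\in L^2$ is \emph{weakly Yang--Mills} on an open set if $\int\langle F,d_\nabla\varphi\rangle=0$ for all smooth skew-Hermitian $1$ forms $\varphi$ with compact support there.

\begin{description}
\item[Corollary 4:] In the Morrey case of Theorem 2, suppose that $\nabla$ is weakly Yang--Mills on $B_2\setminus\Sigma$. If $\varepsilon$ is small enough, the potential $a$ is smooth and Yang--Mills on all of $B_1$.

\item[Proof:] By mollification, the equation holds for bounded $W^{1,2}$ test forms with compact support off $\Sigma$. This class is preserved by conjugation with $e$, so $d+a$ is weakly Yang--Mills on $B_1\setminus\Sigma$.

Compact subsets of $\Sigma$ have zero capacity. Indeed, a compact set of positive capacity carries a probability measure $\mu$ with $\iint|x-y|^{2-n}d\mu\,d\mu<\infty$. The projections of such a measure to almost all $(n-2)$-planes are absolutely continuous \cite[Theorem 9.7]{mat}, which contradicts thinness. Since $F\in L^2$, testing with $\chi_k\varphi$ now extends the equation to $B_1$. Together with $d^*a=0$, it gives
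\[
|\Delta a|\le C|a|\,\big(|\partial a|+|a|^2\big).
\]

What remains is a standard decay argument (compare \cite{mr,tt}). For $B=B(x,\rho)\subset B_1$ put
\[
m(\rho)=\rho^{2-n/2}\big(\|\partial a\|_{L^2(B)}+\rho^{-1}\|a\|_{L^2(B)}\big).
\]
The mean $\bar a$ of $a$ on $B$ is at most $C\varepsilon/\rho$. Applying (\ref{fp}) to $a-\bar a$, we get
\[
\|\,|a|^2\|_{L^2(B)}\le C\varepsilon\rho^{n/2-2}m(\rho).
\]
Let $a_0$ be harmonic on $B$ with the boundary values of $a$. Testing with $a-a_0$, and using (\ref{fp}) again, gives $\|\partial(a-a_0)\|_2\le C\varepsilon\rho^{n/2-2}m(\rho)$. By Poincar\'e's inequality and the interior estimates for $a_0$,
\[
m(\theta\rho)\le(C\theta+C_\theta\varepsilon)\,m(\rho).
\]
Choose $\theta$, and then $\varepsilon$, so that the factor is at most $\theta^{3/4}$. Then $m(\rho)=O(\rho^{3/4})$ locally uniformly. By the Cauchy--Schwarz inequality, the mean of $|\Delta a|$ over $B(x,\rho)$ is $O(\rho^{-3/2})$. The local Newtonian potentials of $\Delta a$ are therefore bounded, and so $a$ is locally bounded. Now $|\Delta a|\le C(1+|\partial a|)$ locally, and elliptic bootstrapping shows that $a$ is smooth. $\blacksquare$
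\end{description}

For $n=4$, finite action gives the smallness hypothesis on small balls. For $n>4$ and \emph{stationary} fields, it follows from small energy on a larger ball, by Price's monotonicity formula \cite{price}. With $\Sigma$ empty, Corollary 4 thus extends the $\varepsilon$-regularity theorems of \cite{mr,cr} to all $L^2$ potentials on Euclidean domains, in every dimension $n\ge4$.

\end{document}
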